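# The operators $Q_{km,kn}$ beyond $t=1/q$: $GL_2$-positivity from a vanishing theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garsia, Leven, Wallach and Xin gave a plethystic formula for $Q_{km,kn}$ at $t=1/q$ and proved a Schur positivity theorem there. We show that their formula is the restriction to $SL_2$ of a formula, valid for all $q,t$, whose coefficients are characters of explicit $GL_2$-modules. We prove the same positivity for $\pm s_\mu[-MX^{m,n}]\cdot1$, in particular for $\pm\nabla^m s_\mu$, and for the shuffle theorem under any line. The unimodality conjecture of Ito and Okada follows. The proofs rest on a vanishing theorem for commuting pairs in a parabolic nilradical.

## 1. Results

Let $k,m,n$ be positive integers with $\gcd(m,n)=1$. Put
$$l=km,\qquad N=kn,\qquad M=(1-q)(1-t),\qquad \delta=\tfrac12\big((l-1)(N-1)+k-1\big).$$
We use the plethystic notation and the operators $D_a$, $Q_{l,N}$ of [GLWX]. The main theorem of that paper says that, at $t=1/q$,
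$$q^\delta Q_{l,N}F=q^{(l-1)N}\frac{[k]_q}{[l]_q}\,F\big[X+M[l]_q/z\big]\,\Omega\big[-z[l]_tX\big]\Big|_{z^N}.\tag{1}$$
It follows that
$$q^\delta(-1)^NQ_{l,N}\cdot1\,\big|_{t=1/q}=\frac{[k]_q}{[l]_q}\,e_N\big[X[l]_q\big],\tag{2}$$
and [GLWX] proves that (2) is Schur positive.

Call a polynomial in $q,t$ **$GL_2$-positive** if it is a nonnegative integer combination of Schur polynomials $s_{(a,b)}(q,t)$. Equivalently, each homogeneous component has nonnegative, symmetric and unimodal coefficients. This is stronger than the usual "$q,t$-Schur positivity", which asks only for Schur coefficients in $\mathbb N[q,t]$.

For dominant $\lambda\in\mathbb Z^l$, let $\chi_\lambda$ be the irreducible character of $GL_l$. Define plethystic operators $\mathsf D_\lambda$ by
$$F\Big[X+M\sum_{i=1}^l z_i^{-1}\Big]\,\Omega\Big[-X\sum_{i=1}^l z_i\Big]=\sum_\lambda\chi_\lambda(z)\,\mathsf D_\lambda F .$$
Then $\mathsf D_\lambda1=(-1)^{|\lambda|}s_{\lambda'}$ if $\lambda$ is a partition, and $\mathsf D_\lambda1=0$ otherwise.

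**Theorem A.** *There are finite-dimensional polynomial $GL_2$-modules $U_\lambda$, given by (7) below, such that for all $q,t$*
$$Q_{l,N}=\sum_{|\lambda|=N}\operatorname{ch}U_\lambda(q,t)\,\mathsf D_\lambda .$$
*The restriction of $U_\lambda$ to $SL_2$ has character*
$$\operatorname{ch}U_\lambda(q,1/q)=q^{-\delta}\frac{[k]_q}{[l]_q}\,\chi_\lambda(1,q,\dots,q^{l-1}).\tag{3}$$
*In particular, $(-1)^NQ_{l,N}\cdot1$ is the Frobenius character of a $GL_2\times S_N$-module.*

At $t=1/q$ this reduces to (1), by substituting $z_i=zt^{i-1}$.

**Theorem B.** *All Schur coefficients of the following symmetric functions are $GL_2$-positive.*

1. *$(-1)^{\iota(\mu)}s_\mu[-MX^{m,n}]\cdot1$, for every partition $\mu$, where $\iota(\mu)=\sum_i\max(\mu_i-i,0)$. For $n=1$ this is $(-1)^{\iota(\mu)}\nabla^ms_\mu$.*
2. *The function $D_{\mathbf b}\cdot1$ of the shuffle theorem for paths under any line [B1].*

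Here $f[-MX^{m,n}]$ is the elliptic Hall algebra operator of [B1]. For $f$ of degree $k$, it is $(-1)^{k(n+1)}\mathbf f_{km,kn}$ in the notation of [GLWX, §3].

**Corollary C.** *Let $l,N\ge1$, $k=\gcd(l,N)$ and $\lambda\vdash N$. Write $\frac{[k]_q}{[l]_q}s_\lambda(1,q,\dots,q^{l-1})=\sum a_iq^i$. Then $a_i=a_{2\delta-i}$, and $0\le a_i\le a_{i+2}$ for $i<\delta$. So the even-indexed and the odd-indexed coefficients are both unimodal.*

This was conjectured by Ito and Okada [IO]. The case $\lambda=(N)$ was also conjectured by Xin and Zhong [XZ].

### Previous results

Neguț [Ne] gave constant term formulas for $Q_{l,N}$ for all $q,t$; they involve cancellation. Mellit [Me] proved the compositional conjecture assumed in [GLWX]. By [Me], [B1], [B2] and LLT positivity [GH], the functions in Theorems A and B have Schur coefficients in $\mathbb N[q,t]$.

To my knowledge, the best results towards $GL_2$-positivity are the following.

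- For $\nabla^me_k$ it follows from Haiman's work on the Hilbert scheme [Ha].
- In the coprime case $k=1$, Galashin and Lam [GL] proved it for the Catalan coefficient. Ma [Ma] realized the whole symmetric function on a filtered finite-dimensional Cherednik module. The $\mathfrak{sl}_2$-action on these modules gives Corollary C for $k=1$.
- For the coefficients of hook Schur functions in Theorem B(2), it can be deduced from link homology, by [CGHM] and [GHM]. These include the Catalan coefficient, for which the problem is studied in [BM] and [LP].
- For $k>1$, the recent Hodge-theoretic constructions [BLM], [BHM] realize other elements of the elliptic Hall algebra, on infinite-dimensional modules.

What is new here is $GL_2$-positivity for every $k$, every $\mu$, every line and every Schur coefficient, together with the vanishing theorem (Theorem D) that produces the modules. Formula (3) is deduced from (2).

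The proof lifts the Cauchy identity argument of [B1], [B2] to coherent sheaves. It uses twisted forms of Bezrukavnikov's standard and costandard exotic sheaves [Be], [MR] and of their parabolic versions [ACR]. We prove the properties we need. From that theory we quote only the invertibility of one functor [BR].

## 2. The vanishing theorem and its consequences

Let $\gamma=(\gamma_1,\dots,\gamma_h)$ be a composition of an integer $l$. Let $P\subset G=GL(V)$, with $V=\mathbb C^l$, be the corresponding block upper triangular group, with Levi subgroup $L$ and nilradical $\mathfrak u$. For $\gamma=(1^l)$ we write $B$ and $\mathfrak n$.

We say that a vector has *weight* $\lambda$ if $\operatorname{diag}(u_i)$ acts on it by $\prod u_i^{-\lambda_i}$. Thus $V^*$ has the unit vectors $e_1,\dots,e_l$ as weights, and the matrix coordinate $x_{ij}$ has weight $e_i-e_j$. Let $W_\lambda$ be the $G$-module with character $\chi_\lambda$ in this convention. We identify $\mathbf b\in\mathbb Z^h$ with the weight equal to $b_i$ throughout block $i$, and write $\mathbb C_{\mathbf b}$ for the corresponding character of $P$.

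Let
$$\mathcal A=\mathbb C[\mathfrak u\oplus\mathfrak u]\otimes{\textstyle\bigwedge}^\bullet[\mathfrak u,\mathfrak u]^*$$
be the Koszul complex, in degrees $\le0$, of the map $(x,y)\mapsto[x,y]\in[\mathfrak u,\mathfrak u]$. For $P=B$ it underlies Neguț's flag Hilbert schemes [Ne]. The group $GL_2$ acts on $\mathcal A$ by linear substitutions in $(x,y)$ and by $\det$ on $[\mathfrak u,\mathfrak u]^*$. This action commutes with $P$ and with the differential. Put
$$U^i_\lambda(\gamma,\mathbf b)=H^i\big(P,\ \mathcal A\otimes\mathbb C_{\mathbf b}\otimes W_\lambda^*\big).$$

Cohomology of $P$ is computed by the Chevalley–Eilenberg complex $(\bigwedge^\bullet\mathfrak u^*\otimes-)^L$. Here that is a finite-dimensional complex of polynomial $GL_2$-modules. By Weyl's formula, $\sum_i(-1)^i\operatorname{ch}U_\lambda^i(\gamma,\mathbf b)$ is the coefficient of $\chi_\lambda$ in
$$H_{\gamma,\mathbf b}=\boldsymbol\sigma\left(z^{\mathbf b}\,\frac{\prod_{(i,j)\in R_2}(1-qt\,z_i/z_j)}{\prod_{(i,j)\in R_1}(1-qz_i/z_j)(1-tz_i/z_j)}\right).\tag{4}$$
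Here $\boldsymbol\sigma$ is Weyl symmetrization and the fraction is expanded in powers of $q,t$. The set $R_1$ consists of the pairs $i<j$ in distinct blocks, and $R_2$ of those in distinct nonadjacent blocks.

A real sequence $(c_i)$ is *almost decreasing* if $c_i>c_j-1$ for all $i<j$. It is *almost increasing* if $c_j>c_i-1$ for all $i<j$. Call $(\gamma,\mathbf b)$ **admissible** if there is an irrational $p$ such that, with $\tau_i=b_1+\dots+b_i-ip$ for $0\le i\le h$,
$$(\tau_i-\gamma_i)_{i=1}^h\ \text{is almost decreasing},\qquad(\tau_{i-1}-\gamma_i)_{i=1}^h\ \text{is almost increasing}.$$
These inequalities are modelled on the "dens" of [B2].

**Theorem D.** *If $(\gamma,\mathbf b)$ is admissible, then $U^i_\lambda(\gamma,\mathbf b)=0$ for all $i\ne0$ and all $\lambda$. Hence the coefficient of $\chi_\lambda$ in $H_{\gamma,\mathbf b}$ is the character of the $GL_2$-module $U^0_\lambda(\gamma,\mathbf b)$.*

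We prove this in §§3–6. First we deduce the results of §1, using two published facts.

**Fact 1** ([B1, §3], [B2, §2.3]). There is a linear map $\psi$, with values in operators on symmetric functions, such that
$$\psi:\ \boldsymbol\sigma\Big(z^{\mathbf a}\prod_{i<j}\frac{1-qt\,z_i/z_j}{(1-qz_i/z_j)(1-tz_i/z_j)}\Big)\longmapsto(-1)^{|\mathbf a|}D_{a_1}\cdots D_{a_l}.$$
The span of these series contains every $H_{\gamma,\mathbf b}$.

Composing the $D_a$ as in [GLWX, (1.6)] gives the following formula on the spanning series, and hence on their span:
$$\psi\Big(\sum c_\lambda\chi_\lambda\Big)=\sum(-1)^{|\lambda|}c_\lambda\mathsf D_\lambda .\tag{5}$$
In particular, this operator sends $1$ to $\sum c_\lambda s_{\lambda'}$, summed over partitions.

**Fact 2** ([B3, Theorem 8.3.1], as stated in [B2, §2.4]). Rotate $\mu$ by $180^\circ$. Replace each box of content $c$ by $m$ boxes of contents $mc-m+1,\dots,mc$ in the same column. Let $\gamma_1,\dots,\gamma_h$ be the lengths of the diagonals of the resulting skew shape, by increasing content. Let $\alpha_i,\omega_i\in\{0,1\}$ be the numbers of rows that start, respectively end, on diagonal $i$. Put
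$$b_i=\alpha_i-\omega_i+\lceil in/m\rceil-\lceil(i-1)n/m\rceil .$$
Then
$$s_\mu[-MX^{m,n}]=(-qt)^{\iota(\mu)}(qt)^{\sum\binom{\gamma_i}2}\,\psi(H_{\gamma,\mathbf b}).\tag{6}$$

**Proof of Theorem B.** By (5), (6) and Theorem D, it suffices to check admissibility.

(1) Take $p=n/m-\epsilon$ with $\epsilon>0$ small and irrational. Put $\phi_i=\lceil in/m\rceil-ip\in[0,1)$. Then $\phi_i=i\epsilon$ if $m\mid i$, and $\phi_i>1/m$ otherwise. Counting rows gives $\sum_{j\le i}(\alpha_j-\omega_j)=\gamma_i-\omega_i$. Therefore
$$\tau_i-\gamma_i=\phi_i-\omega_i,\qquad\tau_{i-1}-\gamma_i=\phi_{i-1}-\alpha_i .$$

If $m\nmid i$, then diagonals $i$ and $i+1$ occupy the same columns, so $\omega_i=\alpha_{i+1}=1$. The sequence $\omega_m,\omega_{2m},\dots$ records the row ends of the rotated diagram before stretching. Those ends all lie in its last column, so this sequence is weakly increasing.

Suppose the first condition fails for some $i<j$. Then $\omega_i=1$, $\omega_j=0$ and $\phi_i\le\phi_j$. This forces $m\mid j$ and then $m\mid i$, contradicting the monotonicity just noted. Suppose the second condition fails for some $i<j$. Then $\alpha_i=0$ and $\phi_{j-1}\le\phi_{i-1}$. But $\alpha_i=0$ gives $\phi_{i-1}=(i-1)\epsilon<\phi_{j-1}$.

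(2) Write the line as $y=s-px$. We may take $p$ irrational without changing the paths below it. By [B1], $D_{\mathbf b}=\psi(H_{(1^l),\mathbf b})$, where now $l=\lfloor s/p\rfloor+1$. Here $b_1+\dots+b_i=\lfloor s\rfloor-\lfloor s-ip\rfloor$ for $i<l$, and $|\mathbf b|=\lfloor s\rfloor$. So $\tau_i+s-\lfloor s\rfloor$ lies in $[0,1)$ for $i<l$ and is less than $1$ for $i=l$. Both conditions follow. ∎

**Proof of Theorem A and Corollary C.** By [GLWX, (3.11), (3.14)],
$$(-1)^NQ_{l,N}=\sum_{a=1}^k(-qt)^{1-a}s_{(a,1^{k-a})}[-MX^{m,n}].$$
For the hook $(a,1^{k-a})$ we have $\iota=a-1$ and $\gamma=(1^l)$. Its vector $\mathbf b^{(a)}$ has $i$-th partial sum $\lceil in/m\rceil+1$ for $i\in\{m,2m,\dots,(a-1)m\}$, and $\lceil in/m\rceil$ for all other $i$. By (6), $(-1)^NQ_{l,N}=\sum_a\psi(H_{(1^l),\mathbf b^{(a)}})$. So (5) and Theorem D give the expansion in Theorem A, with
$$U_\lambda=\bigoplus_{a=1}^kH^0\big(B,\ \mathcal A\otimes\mathbb C_{\mathbf b^{(a)}}\otimes W_\lambda^*\big).\tag{7}$$

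For partitions $\lambda$, formula (3) follows from (2) and the Cauchy formula. Replacing $(n,\lambda)$ by $(n+m,\lambda+(1^l))$ changes neither side of (3), so it holds for all $\lambda$. Corollary C is the symmetry and unimodality of the weight multiplicities of an $SL_2$-module. ∎

## 3. Supports and leading terms

From now on $k$ is a free index. An *extension* of given objects means an object obtained from them by finitely many distinguished triangles, without shifts.

A finite sequence $(A_i)$ is *exceptional* if all $\operatorname{Hom}^\bullet(A_i,A_j)$ are finite-dimensional, vanish for $i>j$, and equal $\mathbb C$ for $i=j$. We use the following standard fact.

**(E)** Every object $F$ of the triangulated category generated by an exceptional sequence is an extension of objects $\Gamma_i\otimes A_i$, one for each $i$, where $\Gamma_i$ is a finite-dimensional graded vector space. If objects $A'_i$ satisfy $\operatorname{Hom}^\bullet(A'_i,A_j)=\delta_{ij}\mathbb C$, then $\Gamma_i=\operatorname{Hom}^\bullet(A'_i,F)$.

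Let $\mathbb X_\gamma\subset\mathbb Z^l$ be the set of weights that weakly decrease in each block. Write $\lambda_{i,j}$ for entry $j$ of block $i$. Let $E_\lambda$ be the irreducible $L$-module indexed by $\lambda\in\mathbb X_\gamma$, and put $\mathcal V(\lambda)=\mathbb C[\mathfrak u]\otimes E_\lambda$. These objects generate a triangulated subcategory $\mathcal D_\gamma\subset D^b\mathrm{Coh}^P(\mathfrak u)$.

Write $\mu\succ\lambda$ if $|\mu|=|\lambda|$ and the sum of the first $k$ blocks of $\mu-\lambda$ is nonnegative for all $k$ and positive for some $k$. The action of the centre of $L$ on the Chevalley–Eilenberg complex shows the following.

**(H)** $\operatorname{Hom}^\bullet(\mathcal V(\mu),\mathcal V(\lambda))$ is finite-dimensional. It is $\mathbb C$ if $\mu=\lambda$, and otherwise it vanishes unless $\mu\succ\lambda$.

So (E) applies, and each $F\in\mathcal D_\gamma$ is an extension of objects $F_\lambda\otimes\mathcal V(\lambda)$, one for each $\lambda$. The graded space $F_\lambda$ is the multiplicity of $E_\lambda$ in the derived fibre of $F$ at $0$. Thus $F\mapsto F_\lambda$ turns triangles into long exact sequences. Put $\operatorname{supp}F=\{\lambda:F_\lambda\ne0\}$.

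Fix a *parameter* $\tau\in\mathbb R^h$ with $\tau_i-\tau_j\notin\mathbb Z$ for $i\neq j$. Put
$$\theta_{i,j}=\tau_i-j,\qquad v(\lambda)=\lambda+\theta .$$
Write $\mu\le\lambda$ if $v(\mu)$ lies in the convex hull of the permutations of $v(\lambda)$. Equivalently, $\sum g(v(\mu)_{i,j})\le\sum g(v(\lambda)_{i,j})$ for every convex function $g$. This is a preorder on $\mathbb Z^l$ and a partial order on $\mathbb X_\gamma$. Only finitely many weights lie below a given one. Adding a constant to all $\tau_i$ does not change the order.

Say that $F$ has *leading term* $\lambda$ if $F_\lambda=\mathbb C$, in degree $0$, and all of $\operatorname{supp}F$ is $\le\lambda$. Such an $F$ is

- *costandard*, written $\nabla_\lambda$, if $\operatorname{Hom}^\bullet(\mathcal V(\mu),F)=0$ unless $\mu\ge\lambda$;
- *standard*, written $\Delta_\lambda$, if $\operatorname{Hom}^\bullet(F,\mathcal V(\mu))=0$ unless $\mu\ge\lambda$.

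These objects are unique, by the next lemma and its dual.

**Lemma 1.** *Let $F,F'$ have leading term $\lambda$. Suppose that $\operatorname{Hom}^\bullet(\mathcal V(\mu),F\oplus F')=0$ for all $\mu\ne\lambda$ in $\operatorname{supp}(F\oplus F')$. Then $F\cong F'$.*

*Proof.* Both objects become isomorphic to $\mathcal V(\lambda)$ in the Verdier quotient by these $\mathcal V(\mu)$. The quotient functor is fully faithful on their right orthogonal. ∎

## 4. Standard and costandard objects

**Proposition 2.** *The objects $\nabla_\lambda$ and $\Delta_\lambda$ exist for all $\lambda\in\mathbb X_\gamma$, and they have the following properties.*

*(a) $\operatorname{Hom}^\bullet(\Delta_\mu,\nabla_\lambda)=\delta_{\mu\lambda}\mathbb C$. Also $\operatorname{Hom}^\bullet(F,\nabla_\lambda)=\mathbb C$ whenever $F$ has leading term $\lambda$. Any finite set of $\nabla$'s, or of $\Delta$'s, can be ordered into an exceptional sequence.*

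*(b) $\operatorname{Hom}^i(\Delta_\mu,\nabla_\lambda\otimes W)=0$ for $i\ne0$ and every finite-dimensional $G$-module $W$.*

*(c) If $\nu\in\operatorname{supp}\nabla_\lambda$ and $g$ is convex and nonincreasing, then for every $k$*
$$\sum_{i\le k}\sum_jg(v(\nu)_{i,j})\le\sum_{i\le k}\sum_jg(v(\lambda)_{i,j}).$$
*For $\nu\in\operatorname{supp}\Delta_\lambda$ the same holds with sums over $i\ge k$.*

*Proof.* In Steps 1–3 we take $P=B$. Then $\theta\in\mathbb R^l$ is any vector with non-integer differences, and we write $\mathcal O(\lambda)$ for $\mathcal V(\lambda)$.

**Step 1: if $v(\lambda)$ is almost decreasing, then $\mathcal O(\lambda)$ is costandard.**

By (H) it suffices to show that $\mu\succ\lambda$ implies $\mu\ge\lambda$. Match the positive and negative units of $\mu-\lambda$ in order. This writes $\mu-\lambda$ as a sum of vectors $e_i-e_j$ with $i<j$, where no index occurs with both signs. Add these vectors to $v(\lambda)$ one at a time. Just before $e_i-e_j$ is added, the current vector $u$ satisfies $u_i-u_j>-1$. So $u$ lies on the segment joining $u+e_i-e_j$ to its image under the transposition $(i\,j)$. Hence $\lambda\le\mu$.

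**Step 2: reflection functors.**

Identify $\mathrm{Coh}^B(\mathfrak n)$ with $\mathrm{Coh}^G(\widetilde{\mathcal N})$, where $\widetilde{\mathcal N}=G\times^B\mathfrak n$. Fix a simple reflection $s=s_i$ with minimal parabolic $P_i$. Let $D\subset\widetilde{\mathcal N}$ be the divisor $x_{i,i+1}=0$, so that $\mathcal O(-D)=\mathcal O(e_i-e_{i+1})$. It is a $\mathbb P^1$-bundle $\pi:D\to T^*(G/P_i)$. Let $Z\subset\widetilde{\mathcal N}^2$ be the reduced union of the diagonal and $D\times_{T^*(G/P_i)}D$.

By [BR, §1], the Fourier–Mukai functor $T$ with kernel $\mathcal O_Z$ is an equivalence. This holds $G$-equivariantly, since the kernel is equivariant and the adjunction maps can be tested after forgetting $G$.

Restricting $\mathcal O_Z$ to its second component gives triangles
$$F(-D)\to TF\to\pi^*\pi_*(F|_D).$$
For $F=\mathcal O$, this shows that the natural map $\mathcal O\to T\mathcal O$ is an isomorphism. The bundle $\mathcal O(e_{i+1})$ has degree $-1$ on the fibres of $\pi$, so $T\mathcal O(e_{i+1})=\mathcal O(e_i)$. The projection formula now gives, for every $P_i$-module $E$,
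$$T(E\otimes\mathcal O)=E\otimes\mathcal O,\qquad T(E\otimes\mathcal O(e_{i+1}))=E\otimes\mathcal O(e_i).\tag{8}$$

Let $\Sigma(\lambda)$ be the set of $\mu$ such that $v(\mu)$ lies on the segment from $v(\lambda)$ to $sv(\lambda)$. Suppose first that $0<\theta_i-\theta_{i+1}<1$. If $\lambda_i\ge\lambda_{i+1}$, then $\Sigma(\lambda)$ is the set of weights of an irreducible $P_i$-module. If $\lambda_i<\lambda_{i+1}$, it is such a set translated by $e_{i+1}$. In both cases (8) gives a bundle filtered by the $\mathcal O(\mu)$, $\mu\in\Sigma(\lambda)$, whose image under $T$ is filtered by the $\mathcal O(s\mu)$. Induction on $|\Sigma(\lambda)|$ then gives, for $\Phi=T$,
$$\operatorname{supp}\Phi\mathcal O(\lambda)\subset s\Sigma(\lambda),\qquad(\Phi\mathcal O(\lambda))_{s\lambda}=\mathbb C.\tag{9}$$
For general $\theta$, put $a=\lfloor\theta_i-\theta_{i+1}\rfloor$ and $\Phi F=T(F\otimes\mathcal O(ae_i))\otimes\mathcal O(-ae_{i+1})$. Then (9) again holds.

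The map $\lambda\mapsto s\lambda$ identifies the orders for $\theta$ and $s\theta$. By (9), $\Phi$ carries leading term $\lambda$ for $\theta$ to leading term $s\lambda$ for $s\theta$. By induction on the order, $\Phi^{-1}\mathcal O(s\mu)$ is supported on weights $\le\mu$. So $\Phi$ carries a costandard object for $(\lambda,\theta)$ to one for $(s\lambda,s\theta)$. It also commutes with tensoring by $G$-modules.

**Step 3: full flags.**

We construct $\nabla_\lambda$ by induction on the number of pairs $i<j$ with $v_i<v_j$, where $v=v(\lambda)$. If $v$ is decreasing, take $\mathcal O(\lambda)$. If $v_i<v_{i+1}$, apply Step 2 to the object for $(s_i\lambda,s_i\theta)$. The result depends only on $\lambda$ and the integers $\lfloor\theta_i-\theta_j\rfloor$. It has two further properties.

(i) *$\nabla_\lambda\otimes V^*$ is an extension of the $\nabla_{\lambda+e_j}$.* If $v$ is decreasing, every $v+e_j$ is almost decreasing, so this follows from Step 1. Each $\Phi$ preserves the statement.

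(ii) Let $I(v)$ be the set of vectors obtained from $v$ by repeatedly exchanging two entries so that the larger one moves left. *If $\nu\in\operatorname{supp}\nabla_\lambda$, then $v(\nu)$ lies in the convex hull of $I(v)$.* Indeed, $I(v)$ is a lower Bruhat interval. When $v_i<v_{i+1}$, it contains $I(s_iv)\cup s_iI(s_iv)$ by the subword property. Now use (9) and induction.

By (ii) and convexity, inequality (c) holds for $\nabla_\lambda$. So does its variant (c′), in which $g$ is convex and nondecreasing and the sums are over $i\ge k$.

**Step 4: partial flags.**

Return to general $\gamma$. Put $\theta^\epsilon_{i,j}=\theta_{i,j}+\epsilon j$. For $\lambda\in\mathbb Z^l$, let $F^\lambda$ be the costandard object on $\mathfrak n$ for $(\lambda,\theta^\epsilon)$. It does not depend on the small number $\epsilon>0$. Letting $\epsilon\to0$, we find that its support is $\le\lambda$ and satisfies (c) and (c′). Likewise $\operatorname{Hom}^\bullet(\mathcal O(\nu),F^\lambda)=0$ unless $\nu\ge\lambda$.

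Define $\Pi F=R\operatorname{Ind}_B^P(F\otimes^{\mathbf L}_{\mathbb C[\mathfrak n]}\mathbb C[\mathfrak u])$. By Bott's theorem, $\Pi\mathcal O(\nu)=0$ if $v(\nu)$ has a repeated entry. Otherwise it is a shift of $\mathcal V(\nu^+)$, where $v(\nu^+)$ is $v(\nu)$ sorted within blocks. There is no shift if $\nu=\nu^+$. Hence $\operatorname{supp}\Pi F^\lambda$ is $\le\lambda$ and satisfies (c) and (c′).

Frobenius reciprocity and the Koszul resolution of $\mathbb C[\mathfrak u]$ show that $R\operatorname{Hom}(\mathcal V(\mu),\Pi F)$ is built from shifts of the complexes $R\operatorname{Hom}(\mathcal O(\mu'-\beta),F)$. Here $\mu'$ is a weight of $E_\mu$, and $\beta$ is a sum of distinct positive roots of $L$. Let $W_L$ be the Weyl group of $L$. Then $\mu'\in\operatorname{conv}(W_L\mu)$ and $\theta-\beta\in\operatorname{conv}(W_L\theta)$. Since $\mu$ and $\theta$ are both $L$-dominant, $\mu'-\beta\le\mu$. Therefore
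$$\operatorname{Hom}^\bullet(\mathcal V(\mu),\Pi F^\lambda)=0\quad\text{unless }\mu\ge\lambda.\tag{10}$$

Suppose $\lambda\in\mathbb X_\gamma$. If $\nu^+=\lambda\ne\nu$, the rearrangement inequality gives $\|\nu+\theta^\epsilon\|>\|\lambda+\theta^\epsilon\|$, so $\nu\notin\operatorname{supp}F^\lambda$. Thus $\Pi F^\lambda$ has leading term $\lambda$, and by (10) it is $\nabla_\lambda$.

Suppose instead that $v(\lambda)$ has a repeated entry. For $\mu\in\mathbb X_\gamma$ the entries of $v(\mu)$ are distinct, so $\mu\le\lambda\le\mu$ is impossible. Then (10) gives $\operatorname{End}(\Pi F^\lambda)=0$, so $\Pi F^\lambda=0$.

If $\lambda\in\mathbb X_\gamma$, every $\lambda+e_j$ falls into one of these two cases. So by (i), $\nabla_\lambda\otimes V^*$ is an extension of costandard objects.

**Step 5: conclusion.**

Write $\mathcal V(\lambda)^\vee=\mathcal V(\lambda^*)$. For the parameter $\tau_i^*=\gamma_i+1-\tau_i$, the vector attached to $\lambda^*$ is $-v(\lambda)$ with each block reversed. So the dual of the costandard object for $(\lambda^*,\tau^*)$ is $\Delta_\lambda$, and (c′) becomes (c) for $\Delta_\lambda$.

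By (c) with $g(x)=-x$, no $\nu\in\operatorname{supp}\nabla_\lambda$ satisfies $\lambda\succ\nu$. So (H) gives $\operatorname{Hom}^\bullet(\mathcal V(\lambda),\nabla_\lambda)=\mathbb C$. By the definition of $\nabla_\lambda$, the same holds with $\mathcal V(\lambda)$ replaced by any object with leading term $\lambda$. The definitions also show that $\operatorname{Hom}^\bullet(\nabla_\mu,\nabla_\lambda)\ne0$ forces $\mu\ge\lambda$, and that $\operatorname{Hom}^\bullet(\Delta_\mu,\nabla_\lambda)\ne0$ forces $\mu\ge\lambda\ge\mu$. With duality, this proves (a).

Every irreducible $W$ is a direct summand of some $(V^*)^{\otimes a}\otimes\det^c$. Tensoring with $\det^c$ preserves costandard objects. So (b) follows from (a) and Step 4. ∎

## 5. A Cauchy filtration

Let $(\gamma,\mathbf b)$ be admissible, with $\tau_0,\dots,\tau_h$ as in §2. Their differences are irrational. In this section blocks are indexed by $0,\dots,h$, and block $i$ always has parameter $\tau_i$. We vary the block sizes $\mathbf r=(r_0,\dots,r_h)$, ignoring empty blocks.

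Fix $d\ge0$. A *tuple* is a sequence $a=(a_0,\dots,a_h)$ of partitions of total size $d$. It *fits* $\mathbf r$ if each $a_i$ has at most $r_i$ parts, and it is then a weight in $\mathbb X_{\mathbf r}$. By the convex function criterion, the order between two tuples does not depend on $\mathbf r$. An object is *polynomial* if its support consists of tuples.

**Lemma 3.** *Let $a$ fit $\mathbf r$. If $(\tau_i-r_i)$, taken over the nonempty blocks, is almost decreasing, then $\nabla_a$ is polynomial. If it is almost increasing, then $\Delta_a$ is polynomial.*

*Proof.* Let $\nu\in\operatorname{supp}\nabla_a$, and let block $k$ be nonempty. Let $\zeta$ be the minimum of $\tau_i-r_i$ over nonempty blocks $i\le k$. Apply (c) with $g(x)=\max(\zeta-x,0)$. The right side is zero, so
$$\nu_{k,r_k}+\tau_k-r_k\ge\zeta>\tau_k-r_k-1.$$
Hence $\nu_{k,r_k}\ge0$. For $\Delta_a$, use the blocks $i\ge k$. ∎

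Given sizes $\mathbf r$ and $\mathbf s$, let $x'\in\mathfrak u_{\mathbf r}$ and $x\in\mathfrak u_{\mathbf s}$. Let $y$ be a block matrix with blocks $y_{ij}$ of size $r_i\times s_j$, vanishing for $i>j$. Form the Koszul complex of the equations $(x'y-yx)_{ij}=0$, $i<j$, with matrices $\xi_{ij}$ of odd generators. It is equivariant for $P_{\mathbf r}\times P_{\mathbf s}$.

Let $K_{\mathbf r,\mathbf s}$ be its part of total degree $d$ in $y$ and $\xi$. This is a bounded complex of vector bundles on $\mathfrak u_{\mathbf r}\times\mathfrak u_{\mathbf s}$. Its terms are filtered by bundles $\mathcal V(a)\boxtimes\mathcal V(c)^\vee$, where $a,c$ are tuples.

For $K=K_{\mathbf r,\mathbf r}$, take group cohomology in the second or first factor, respectively, to define
$$K'C=R\Gamma(1\times P_{\mathbf r},\,K\otimes C),\qquad K''A=R\Gamma(P_{\mathbf r}\times1,\,A^\vee\otimes K)^\vee .$$
These are objects of $\mathcal D_{\mathbf r}$, and
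$$\operatorname{Hom}^\bullet(A\boxtimes C^\vee,K)=\operatorname{Hom}^\bullet(A,K'C)=\operatorname{Hom}^\bullet(K''A,C).\tag{11}$$

**Lemma 4.** *If $C$ is polynomial, then $(K'C)_\lambda\cong C_\lambda\cong(K''C)_\lambda$ for all $\lambda$.*

*Proof.* Transposition in the antidiagonal exchanges $K'$ and $K''$, so we treat $K'$. By (E) we may take $C=\mathcal V(c)$.

Let $V_i'$ and $V_i$ be the standard modules of block $i$ in the first and second factor. The fibre of $K'C$ at $x'=0$ is the finite-dimensional complex of $\prod GL(V_i)$-invariants in
$$R\otimes\bigotimes_iS_{c_i}(V_i^*).$$
Here $S_{c_i}$ is a Schur functor. The algebra $R$ is free graded-commutative on the entries of the $y_{ii}$ and of $y_{ij},\xi_{ij},x_{ij},\eta_{ij}$ for $i<j$, where the $\eta_{ij}$ are the Chevalley–Eilenberg generators.

The differential is $\partial_0+\partial_1$, where $\partial_e$ raises the total degree in the $y_{ii}$ by $e$. Up to signs,
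$$\partial_1\xi_{ij}=y_{ii}x_{ij},\qquad\partial_1y_{ij}=y_{ii}\eta_{ij}\qquad(i<j),$$
and $\partial_1$ kills the other generators. By the spectral sequence of this double complex, it suffices to show that the $\partial_1$-cohomology is $\bigotimes_iS_{c_i}(V_i'^*)$, in degree $0$.

With respect to $\partial_1$ we have $R=\bigotimes R_i$, where $R_i$ is generated by the matrices with first index $i$. Write $R_i=\mathbb C[y_{ii}]\oplus R_i^+$, where $R_i^+$ has positive degree in the other generators. After $\det y_{ii}$ is inverted, $\partial_1$ pairs off those generators, so $R_i^+$ becomes acyclic.

Now $\mathbb C[y_{ii}]=\bigoplus_\kappa S_\kappa(V_i'^*)\otimes S_\kappa(V_i)$, summed over partitions. Inverting the determinant only adds the terms in which $\kappa$ has a negative entry. The group $GL(V_i)$ acts on the other generators of $R_i$ trivially or through $V_i^*$. Hence inverting $\det y_{ii}$ does not change the $GL(V_i)$-invariants of $R_i^+\otimes S_{c_i}(V_i^*)$, and these invariants are acyclic. So $(R_i\otimes S_{c_i}(V_i^*))^{GL(V_i)}$ has cohomology $S_{c_i}(V_i'^*)$, in degree $0$.

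Finally, $GL(V_i)$ acts trivially on $R_j$ for $j>i$. Taking invariants and cohomology successively for $i=0,1,\dots,h$ proves the claim. ∎

**Proposition 5.** *Let $\mathbf r=(0,\gamma_1,\dots,\gamma_h)$ and $\mathbf s=(\gamma_1,\dots,\gamma_h,0)$. Then $K_{\mathbf r,\mathbf s}$ is an extension of the objects $\nabla_a^{\mathbf r}\boxtimes(\Delta_a^{\mathbf s})^\vee$, where $a$ runs over the tuples that fit both $\mathbf r$ and $\mathbf s$.*

*Proof.* **Large blocks.** Put $w_i=\lfloor\tau_i\rfloor+w$, with the integer $w$ so large that all $w_i>l$. Then $(\tau_i-w_i)$ is both almost increasing and almost decreasing. By Lemma 3, the objects $\nabla_a,\Delta_a\in\mathcal D_{\mathbf w}$ are polynomial. By their leading terms, each of the two families generates all polynomial objects.

So $K_{\mathbf w,\mathbf w}$ lies in the category generated by the $\nabla_a\boxtimes\Delta_c^\vee$. By Proposition 2(a) and the Künneth formula, these form an exceptional sequence with dual objects $\Delta_a\boxtimes\nabla_c^\vee$. By (E) and (11), the multiplicity of $\nabla_a\boxtimes\Delta_c^\vee$ is
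$$\operatorname{Hom}^\bullet(\Delta_a,K'\nabla_c)=\operatorname{Hom}^\bullet(K''\Delta_a,\nabla_c).$$
By Lemma 4, $K'\nabla_c$ and $K''\Delta_a$ have leading terms $c$ and $a$. The left side therefore vanishes unless $a\le c$. The right side vanishes unless $c\le a$, and it is $\mathbb C$ when $a=c$. Hence
$$K_{\mathbf w,\mathbf w}\ \text{is an extension of the }\nabla_a\boxtimes\Delta_a^\vee,\ \text{one for each tuple }a.\tag{12}$$

**Truncation.** Split $\mathbb C^{w_i}=\mathbb C^{r_i}\oplus\mathbb C^{w_i-r_i}$, and let $\mathbb G_m$ scale the second summands. For $F\in\mathcal D_{\mathbf w}$, let $F|_{\mathbf r}$ be the $\mathbb G_m$-invariant part of the derived restriction of $F$ to $\mathfrak u_{\mathbf r}$. This triangulated functor commutes with duals. It sends $\mathcal V(a)$ to $\mathcal V(a)$ if the tuple $a$ fits $\mathbf r$, and to $0$ otherwise. Define $F|_{\mathbf s}$ in the same way.

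Truncating $K_{\mathbf w,\mathbf w}$ in both factors deletes the extra rows and columns of $y$ and $\xi$. This yields $K_{\mathbf r,\mathbf s}$, and likewise $K_{\mathbf r,\mathbf r}$ or $K_{\mathbf s,\mathbf s}$. By (12), it remains to prove two claims:

- $\nabla_a|_{\mathbf r}$ is $\nabla_a^{\mathbf r}$ if $a$ fits $\mathbf r$, and is $0$ otherwise;
- $\Delta_a|_{\mathbf s}$ is $\Delta_a^{\mathbf s}$ if $a$ fits $\mathbf s$, and is $0$ otherwise.

**Tuples that do not fit.** Suppose some $\nu\in\operatorname{supp}\nabla_a$ fits $\mathbf r$. We show that $a$ fits $\mathbf r$. Inequality (c) with $k=0$ and $g(x)=-x$ gives $|a_0|\le|\nu_0|=0$.

For $k\ge1$, put $\zeta=\min_{1\le i\le k}(\tau_i-\gamma_i)$ and $g(x)=\max(\zeta-x,0)$. Let $S(\lambda)=\sum_{i\le k}\sum_jg(v(\lambda)_{i,j})$. Since $\nu$ fits $\mathbf r$, we have $S(\nu)=S(0)$. Also $S(a)\le S(0)$, term by term. This last inequality is strict if $a_{k,\gamma_k+1}>0$, because admissibility gives $\zeta>\tau_k-\gamma_k-1$. But (c) says that $S(\nu)\le S(a)$. So $a$ fits $\mathbf r$.

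**Tuples that fit.** It follows that $K_{\mathbf r,\mathbf r}$ is an extension of the objects $\nabla_a|_{\mathbf r}\boxtimes(\Delta_a|_{\mathbf r})^\vee$, one for each $a$ that fits $\mathbf r$. For such $a$, both $\nabla_a|_{\mathbf r}$ and $\Delta_a|_{\mathbf r}$ have leading term $a$.

Let $c$ fit $\mathbf r$. Then $K''\mathcal V(c)$ is an extension of the objects
$$\operatorname{Hom}^\bullet(\mathcal V(c),\nabla_a|_{\mathbf r})^*\otimes\Delta_a|_{\mathbf r}.$$
Any $a$ that is maximal among those with a nonzero Hom space lies in the support of this extension. By Lemma 4 that support is $\{c\}$. So $\operatorname{Hom}^\bullet(\mathcal V(c),\nabla_a|_{\mathbf r})=0$ unless $c\ge a$. The object $\nabla_a^{\mathbf r}$ is polynomial, by Lemma 3 and admissibility. Lemma 1 now gives $\nabla_a|_{\mathbf r}\cong\nabla_a^{\mathbf r}$.

This proves the first claim. For the second, repeat the last two arguments with sums over $i\ge k$, with the empty block $h$ in place of block $0$, and with $K'$ for $K_{\mathbf s,\mathbf s}$ in place of $K''$. The hypothesis needed is that $(\tau_i-s_i)_{i<h}=(\tau_i-\gamma_{i+1})_{i<h}$ is almost increasing. This is the second admissibility condition. ∎

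## 6. Proof of Theorem D

Keep $\mathbf r$ and $\mathbf s$ as in Proposition 5. Both have nonempty blocks $\gamma_1,\dots,\gamma_h$, so $P_{\mathbf r}=P_{\mathbf s}=P$. The block $y_{ij}$ is the $(i,i')$ block of an $l\times l$ matrix, where $i'=j+1$. Thus $y$ ranges over $\mathfrak u$, and the equations with $i<j$ take values in $[\mathfrak u,\mathfrak u]$.

Restrict $K_{\mathbf r,\mathbf s}$ to $x'=x$ and to the diagonal copy of $P$. The result is the summand $\mathcal A_d$ of $\mathcal A=\bigoplus_d\mathcal A_d$ of degree $d$ in $y$ and $\xi$. By Proposition 5, $R\Gamma(P,\mathcal A_d\otimes\mathbb C_{\mathbf b}\otimes W_\lambda^*)$ is an extension of the complexes
$$R\operatorname{Hom}\big(\Delta_a^{\mathbf s},\ \nabla_a^{\mathbf r}\otimes\mathbb C_{\mathbf b}\otimes W_\lambda^*\big).\tag{13}$$

In $\mathcal D_\gamma$, the object $\Delta_a^{\mathbf s}$ is standard for the parameter $(\tau_0,\dots,\tau_{h-1})$. The object $\nabla_a^{\mathbf r}$ is costandard for $(\tau_1,\dots,\tau_h)$. So $\nabla_a^{\mathbf r}\otimes\mathbb C_{\mathbf b}$ is costandard for
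$$(\tau_i-b_i)_{i=1}^h=(\tau_{i-1}-p)_{i=1}^h .$$
This differs from $(\tau_0,\dots,\tau_{h-1})$ by a constant, so it defines the same order. By Proposition 2(b), each complex (13) has cohomology only in degree $0$. The same is then true of their extension. Summing over $d$ proves the theorem. ∎
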